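\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[ruled]{algorithm2e}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\GNMR}{\texttt{GNMR}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\PO}{\mathcal P_\Omega}
\newcommand{\Sp}{\mathsf S}
\newcommand{\Lk}{\mathsf L}
\newcommand{\bk}{\mathbf k}
\newcommand{\E}{\mathbb E}
\newcommand{\aim}{|\operatorname{Im}z|}
\DeclareMathOperator{\Tr}{Tr}

\title{Gauss-Newton matrix completion with optimal sample complexity\\ at any condition number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Completing a $\mu$-incoherent $n\times n$ matrix of rank $r$ requires order $\mu rn\log n$ random entries. We prove that this many suffice for the Gauss-Newton method \GNMR{} of Zilber and Nadler, when it is started from a multiscale spectral initialization. The bound holds for all ranks and does not depend on the condition number $\kappa$. Every iterate has rank at most $r$, every iteration uses the same sample, and \GNMR{} converges quadratically without constraints or regularization. The best previous bound for a non-convex method was larger by a factor $\log(2\mu r\kappa)$ and relied on sample splitting. Our main tool is a moment bound for a class of matrix polynomials in the sampling pattern, which is rich enough to follow a nonlinear iteration.
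\end{abstract}

\section{Introduction}
Matrix completion is the task of recovering a matrix $X^*\in\mathbb R^{n_1\times n_2}$ of rank $r$ from its entries on a set $\Omega$. Suppose that $X^*$ is $n\times n$ and $\mu$-incoherent, and that $\Omega$ is uniformly random. Then no method can succeed in general with fewer than order $\mu rn\log n$ entries, as long as this number is $o(n^2)$ \cite{CT10,Har26}.

One class of methods minimizes the nuclear norm over all $n_1\times n_2$ matrices. After a long line of work \cite{CR09,CT10,Che15,DC20}, Hariri \cite{Har26} and Yan et al.\ \cite{Yan26} recently showed that this convex program attains the lower bound. A second class maintains an estimate of rank at most $r$, stored as $UV^\top$. These methods are much cheaper, but their guarantees are weaker. Analyses that reuse one sample require a number of entries at least quadratic in $r$ and in the condition number $\kappa$ \cite{KMO10,SL16,ZL16,TMC21}. Analyses that draw an independent batch at each stage reduce or remove the dependence on $\kappa$ \cite{HW14,JN15}, but pay for the number of batches. The best bound of this kind, due to Cai, Lu and You \cite{CLY26}, is $O(\mu rn\log n\log(2\mu r\kappa))$.

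Zilber and Nadler \cite{ZN22} introduced \GNMR, a Gauss-Newton method on the factors $U,V$. Their completion theorem requires order $\mu rn\max\{\log n,\mu r\kappa^2\}$ entries, and their initialization requires order $\mu r^2\kappa^4n\log n$. They asked whether factorization-based methods can avoid the quadratic dependence on $\kappa$ without sample splitting. A stronger form of their question is: \emph{can such a method reach the information limit, at every rank and condition number, using a single sample throughout?}

In this work we show that it can, given a suitable initialization. Section~\ref{sec:method} describes an initialization that shrinks singular values at a decreasing threshold. In Section~\ref{sec:theory} we state our main result: with this initialization, \GNMR{} recovers $X^*$ from $O(\mu rn\log n)$ entries. The proof is given in Section~\ref{sec:proof} and the appendices.

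Our proof builds on the moment method of Cand\`es and Tao \cite{CT10}, and specifically on the cumulant expansion and the cycle inequality that Hariri \cite{Har26} used to bound a dual certificate. That certificate is built from powers of one linear operator, whereas our iteration is nonlinear. Three new ingredients deal with this. First, we extend the moment bound to a class of polynomials closed under matrix products and sampling. Second, we show that certain products in this class gain an extra factor $(\log n)^{-1/2}$. This gain pays for a shrinkage function steep enough to keep the rank at most $r$, with no assumption on spectral gaps. Third, we show that the true iterates stay close to a polynomial approximation for all times.

\medskip\noindent\textbf{Notation.}
We write $\|\cdot\|_2$ and $\|\cdot\|_F$ for the spectral and Frobenius norms, $A^\dagger$ for the pseudoinverse, and $A^{\mathsf H}$ for the conjugate transpose. The nonzero singular values of $X^*$ are $\sigma_1^*\ge\dots\ge\sigma_r^*$, and $\kappa=\sigma_1^*/\sigma_r^*$. Put $n=\max\{n_1,n_2\}$, $N=n_1+n_2$, $m=|\Omega|$ and $p=m/(n_1n_2)$. The operator $\PO$ sets the entries outside $\Omega$ to zero. The symbols $C,C_1,C_2,\dots$ and $O(\cdot)$ refer to absolute constants.

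\section{Description of the method}\label{sec:method}
Given $(U_t,V_t)$ and a parameter $\alpha$, \GNMR{} \cite[Algorithm~1]{ZN22} computes the minimal norm solution $(\tilde U,\tilde V)$ of
\begin{equation}\label{eq:gnmr}
\min_{U,V}\ \|\PO(U_tV^\top+UV_t^\top-\alpha U_tV_t^\top-X^*)\|_F,
\end{equation}
and sets $(U_{t+1},V_{t+1})=\frac{1-\alpha}2(U_t,V_t)+(\tilde U,\tilde V)$. The choice $\alpha=-1$ is called the updating variant, and $\alpha=0$ the averaging variant. We use these iterations unchanged.

The initialization is given in Algorithm~\ref{alg:init}. It uses the odd function
\begin{equation}\label{eq:f}
f(x)=x\,(1-x^{-2})^2\exp(-x^{-2d}),\qquad f(0)=0,\qquad d=\lceil\sqrt{\log N}\,\rceil .
\end{equation}
This is a smooth threshold: it is negligible for $|x|\le1/2$ and close to $x$ for large $|x|$.

\begin{algorithm}[h]
\caption{Multiscale initialization}\label{alg:init}
\SetKwInOut{Input}{input}
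\Input{$\Omega$, the observed entries $\PO(X^*)$, and the rank $r$}
set $X_0=0$, and let $\lambda_0$ be the smallest integer power of $2$ with $\lambda_0\ge2\|p^{-1}\PO(X^*)\|_2$\;
\For{$t=0,1,\dots$}{
compute the top $r$ singular triplets $(s_i,u_i,v_i)$ of $M_t=X_t+p^{-1}\PO(X^*-X_t)$\;
set $X_{t+1}=\lambda_t\sum_{i\le r}f(s_i/\lambda_t)\,u_iv_i^\top$ and $\lambda_{t+1}=\lambda_t/2$\;
stop if $\sigma_r(X_{t+1})\ge1200\sqrt{r/p}\;\lambda_{t+1}$\;
}
\Return{$(U_0,V_0)=(\bar U\Sigma^{1/2},\bar V\Sigma^{1/2})$, where $\bar U\Sigma\bar V^\top$ is the compact SVD of the last iterate}
\end{algorithm}

Shrinkage with a decreasing threshold goes back to \cite{MHT10,MGC11}. The closest scheme to ours is the multiscale residual initialization of \cite{CLY26}, which uses a hard threshold and is analyzed with an independent batch at each scale. Algorithm~\ref{alg:init} does not need to know $\mu$, $\kappa$ or $\sigma_r^*$. Since $M_t$ is sparse plus rank $r$, multiplying it by a vector takes $O(m+nr)$ operations. Our proof is unchanged if $X_{t+1}$ is replaced by any matrix of rank at most $r$ within spectral distance $N^{-30}\lambda_t$ of it.

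\section{Theoretical results}\label{sec:theory}
\begin{definition}[incoherence \cite{CR09}]
A rank-$r$ matrix with compact SVD $U\Sigma V^\top$ is $\mu$-incoherent if the rows of $U$ have squared norm at most $\mu r/n_1$, and those of $V$ at most $\mu r/n_2$.
\end{definition}

\subsection{Recovery guarantee for matrix completion}
\begin{theorem}[optimal sample complexity]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $X^*\in\mathbb R^{n_1\times n_2}$ be $\mu$-incoherent of rank $r$, and let $\Omega$ be a uniformly random set of
\[
m\ge C\mu rn\log N
\]
entries. Then with probability at least $1-N^{-9}$, Algorithm~\ref{alg:init} stops within $\log_2(\kappa\sqrt n)+14$ iterations, and \GNMR{} with $\alpha\in\{-1,0\}$, started from its output, satisfies
\[
\|U_tV_t^\top-X^*\|_F\le10^{-2^t}\sigma_r^*\qquad\text{for all }t\ge0 .
\]
\end{theorem}

The same holds if each entry is observed independently with probability $p$, where $pn_1n_2\ge C\mu rn\log N$. It also holds for every $\alpha$ if the factors are rebalanced by an SVD before each step, as in \cite[Algorithm~2]{ZN22}.

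\begin{table}[h]
\centering
\caption{Recovery guarantees for $n\times n$ matrices, including the initialization.}\label{tab}
\begin{tabular}{|l l c|}
\hline
Method & Order of $np$ & Sample splitting\\
\hline\hline
Nuclear norm (convex) \cite{Har26,Yan26} & $\mu r\log n$ & no\\
\hline
Projected gradient descent \cite{ZL16} & $\mu r^2\kappa^2\max\{\mu,\log n\}$ & no\\
Constrained \GNMR{} \cite{ZN22} & $\mu r^2\kappa^2\max\{\mu,\kappa^2\log n\}$ & no\\
Riemannian gradient descent \cite{CLY26} & $\mu r\log n\log(n\kappa)$ & yes\\
Riemannian Gauss-Newton \cite{CLY26} & $\mu r\log n\log(2\mu r\kappa)$ & yes\\
\GNMR, Theorem~\ref{thm:main} & $\mu r\log n$ & no\\
\hline
\end{tabular}
\end{table}

\textbf{Comparison to previous works.}
Table~\ref{tab} lists the closest guarantees. To our knowledge, Theorem~\ref{thm:main} is the first for a non-convex method that matches the lower bound for all $\mu$, $r$ and $\kappa$. Relative to \cite[Theorem~3.5]{ZN22}, it removes the term $\mu^2r^2\kappa^2$, the larger cost of the initialization, and the two constraints added there to \eqref{eq:gnmr}. Relative to \cite{CLY26}, it removes both the factor $\log(2\mu r\kappa)$ and the sample splitting. The sample complexity is thus smaller even when $\kappa=1$, by a factor $\log n$ if $r$ is a power of $n$. On the other hand, the Gauss-Newton method of \cite{CLY26} needs only $O(\log(2\mu r\kappa))$ initialization steps, compared with our $O(\log(n\kappa))$. The results of \cite{Har26,Yan26} concern the minimizer of a convex program, and do not bound the iterates of a rank-constrained method.

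\subsection{Initialization and local convergence}
Theorem~\ref{thm:main} follows from two results. Let $\cT$ be the tangent space at $X^*$, namely the set of matrices $X^*B+B'X^*$. The first result contains the main difficulty.

\begin{theorem}[initialization]\label{thm:init}
Under the assumptions of Theorem~\ref{thm:main}, the following hold with probability at least $1-N^{-9}$. First, $\sigma_1^*\le\lambda_0<6\sigma_1^*$. Second, the iterates of Algorithm~\ref{alg:init}, run without the stopping rule, satisfy
\[
\|X_t-X^*\|_2\le8\lambda_t\qquad\text{for all }t\ge0 .
\]
Third,
\begin{equation}\label{eq:tangent}
\|\PO(Z)\|_F\ge\tfrac34\sqrt p\,\|Z\|_F\qquad\text{for all }Z\in\cT .
\end{equation}
\end{theorem}

The second result is deterministic, and is proved in Appendix~\ref{app:local}. It is a version of \cite[Theorem~3.7]{ZN22} without constraints and without $\kappa$.

\begin{theorem}[local convergence]\label{thm:local}
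Assume \eqref{eq:tangent}, $U_0^\top U_0=V_0^\top V_0$, and $\|U_0V_0^\top-X^*\|_F\le\sqrt p\,\sigma_r^*/100$. Let $\alpha\in\{-1,0\}$. Then the quantities
\[
h_t=\|U_tV_t^\top-X^*\|_F+(1+\alpha)\|U_t^\top U_t-V_t^\top V_t\|_F
\]
satisfy $h_{t+1}\le7h_t^2/(\sqrt p\,\sigma_r^*)$ for all $t\ge0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work on the event of Theorem~\ref{thm:init}. By Weyl's inequality, the stopping rule is met once $\sigma_r^*\ge1208\sqrt{r/p}\,\lambda_t$. Since $r/p\le n$ and $\lambda_0<6\sigma_1^*$, this takes at most $\log_2(\kappa\sqrt n)+14$ iterations. Conversely, when the rule is met we have $\sigma_r^*\ge1192\sqrt{r/p}\,\lambda_t$, so
\[
\|X_t-X^*\|_F\le8\sqrt{2r}\,\lambda_t\le\sqrt p\,\sigma_r^*/100 .
\]
Theorem~\ref{thm:local} now gives $7h_t/(\sqrt p\,\sigma_r^*)\le0.07^{2^t}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:init} and key lemmas}\label{sec:proof}
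We first write Algorithm~\ref{alg:init} as a recursion for its sampling noise $W_t$. Lemma~\ref{lem:ref} provides an approximate solution $\bar W_t$ of this recursion which is small in spectral norm. We deduce the theorem by showing that $W_t$ stays close to $\bar W_t$. We then construct $\bar W_t$ as a polynomial of degree $O(\log N)$ in the sampling pattern.

Put $L=\lceil\log N\rceil$ and $\nu=\mu r/\min\{n_1,n_2\}$. The hypothesis reads $p\ge C\nu\log N$. Since $\mu\ge1$ and $p\le1$, it implies $1/p\le1/\nu\le N$. By increasing $C$, we may also assume that $N$ exceeds any given absolute constant.

Unless stated otherwise, each entry is observed independently with probability $p$. In this model $m$ is a mode of $|\Omega|$, so $|\Omega|=m$ has probability at least $N^{-2}$. Passing to the uniform model therefore multiplies failure probabilities by at most $N^2$.

For an $n_1\times n_2$ matrix $X$, let $\mathcal D(X)=\bigl(\begin{smallmatrix}0&X\\X^\top&0\end{smallmatrix}\bigr)$. Put $S=\mathcal D(X^*)$ and $S_t=S/\lambda_t$. Let $P$ be the orthogonal projection onto the range of $S$, so that $P_{ii}\le\nu$. Let $\xi$ be the image under $\mathcal D$ of the matrix with entries $1-p^{-1}\mathbf 1_{(i,j)\in\Omega}$. Define $\cH(Y)=\xi\circ Y$, the entrywise product. Then $\|\cH(Y)\|_F\le N\|Y\|_F$, and
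\begin{equation}\label{eq:W}
\mathcal D(M_t)/\lambda_t=S_t+W_t,\qquad\text{where }W_t=\cH(\mathcal D(X_t)-S)/\lambda_t .
\end{equation}
For $A,A'\in\mathbb C^{N\times N}$ define
\[
\beta(A,A')=\sup_{Y\in\mathbb C^{N\times N},\ \|Y\|_F\le1}\max\bigl\{\|\cH(YA^\top)A'\|_F,\ \|\cH(AY)A'\|_F\bigr\}.
\]
This is a seminorm in each argument, and $\beta(A,A')\le N\|A\|_2\|A'\|_2$.

The first lemma, proved in Appendix~\ref{app:f}, represents $f$ by resolvents.

\begin{lemma}[shrinkage function]\label{lem:f}
For large $N$ there is a complex measure $\omega$, with compact support in $\{z:\frac12\le|z|\le1,\ \aim\ge1/(12\sqrt L)\}$, such that:
\begin{enumerate}
\item[(a)] $\int\aim^{-2}\,d|\omega|\le C$ and $\int z^{-1}d\omega=0$. Moreover, $\int g\,d\omega$ is real whenever $g(\bar z)=\overline{g(z)}$.
\item[(b)] $|f(x)-x-\int(z-x)^{-1}d\omega(z)|\le N^{-30}$ for all real $x$.
\end{enumerate}
In addition, $|f(x)|\le N^{-30}$ for $|x|\le\frac12$, and $|f(x)-x|\le3$ for all real $x$.
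\end{lemma}

Define
\[
\Psi_t(W)=\int\bigl[(z-S_t-W)^{-1}-(z-W)^{-1}\bigr]\,d\omega(z).
\]
Let $W$ be real symmetric with $\|W\|_2\le\frac12$. Applying Lemma~\ref{lem:f}(b) to $S_t+W$ and to $W$, and using $\|f(W)\|_2\le N^{-30}$, gives
\begin{equation}\label{eq:Psi}
\|f(S_t+W)-S_t-\Psi_t(W)\|_2\le3N^{-30}.
\end{equation}

\begin{lemma}[reference sequence]\label{lem:ref}
For every sufficiently small $\delta>0$ there is $C=C(\delta)$ such that the following holds. Let $p\ge C\nu\log N$, and fix a deterministic $\lambda_0\ge\sigma_1^*$. With probability at least $1-N^{-12}$, we have $\beta(P,P)\le\delta$, and there are real symmetric matrices $\bar W_t$ with $\bar W_0=-\cH(S_0)$ and the properties below. Here $t\ge0$ and $z,z'\in\operatorname{supp}\omega$ are arbitrary, and $G_t(z)=(z-\bar W_t)^{-1}$.
\begin{enumerate}
\item[(a)] $\|\bar W_t\|_2\le2\delta$ and $\|\bar W_{t+1}-2\cH(\Psi_t(\bar W_t))\|_F\le N^{-28}$.
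\item[(b)] $(z-S_t-\bar W_t)^{-1}=G_t(z)+G_t(z)JG_t(z)$ for a matrix $J=PJP$ with $\|J\|_2\le2/\aim$.
\item[(c)] $\beta(G_t(z)P,\,G_{t+1}(z')P)\le40\delta$.
\end{enumerate}
\end{lemma}

\subsection{Tracking the reference sequence}
\begin{proof}[Proof of Theorem~\ref{thm:init}]
The interval $[\sigma_1^*,6\sigma_1^*)$ contains at most three powers of $2$. We apply Lemma~\ref{lem:ref} to each of them, with a small absolute constant $\delta$. In the uniform model the total failure probability is at most $3N^{-10}\le N^{-9}$. The bound on $\bar W_0$ gives $\|M_0-X^*\|_2=\|\cH(S)\|_2\le12\delta\sigma_1^*\le\sigma_1^*/2$. Hence the value $\lambda_0$ chosen by the algorithm is one of these powers.

Next, let $Z\in\cT$ and $Y=\mathcal D(Z)$, so that $Y=PY+(I-P)YP$. From $\beta(P,P)\le\delta$ we get $\|P\cH(Y)\|_F=\|\cH(Y)P\|_F\le2\delta\|Y\|_F$. Thus $|\langle Y,\cH(Y)\rangle|\le4\delta\|Y\|_F^2$. This gives $p^{-1}\|\PO(Z)\|_F^2\ge(1-4\delta)\|Z\|_F^2$, which proves \eqref{eq:tangent}.

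Let $\Delta_t=W_t-\bar W_t$ and $\tau_t=\sup_{z\in\operatorname{supp}\omega}\|\Delta_tG_t(z)P\|_F$. We prove by induction that
\begin{equation}\label{eq:ind}
\|\Delta_t\|_F\le N^{-20},\qquad\tau_t\le N^{-22}.
\end{equation}
This holds at $t=0$, since $\Delta_0=0$. Assume it at time $t$. Then $\|W_t\|_2\le\frac12$, so $\sigma_{r+1}(M_t)\le\lambda_t/2$ by \eqref{eq:W}. The function $f$ is odd, and negligible on the discarded singular values. Therefore
\begin{equation}\label{eq:step}
\|\mathcal D(X_{t+1})/\lambda_t-f(S_t+W_t)\|_2\le N^{-30}.
\end{equation}
Together with \eqref{eq:Psi}, this yields $\|W_{t+1}-2\cH(\Psi_t(W_t))\|_F\le N^{-28}$.

Write $G=G_t(z)$ and $R=(z-S_t-\bar W_t)^{-1}$. We have $\|G\|_2\le3$, and the resolvent at $z$ of any real symmetric matrix has norm at most $1/\aim\le12\sqrt L$. By the resolvent identity, in Frobenius norm,
\[
\Psi_t(W_t)-\Psi_t(\bar W_t)=\int(R\Delta_tR-G\Delta_tG)\,d\omega+O(L^{3/2}\|\Delta_t\|_F^2).
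\]
Put $A=GP$, so that $A^\top=PG$. By Lemma~\ref{lem:ref}(b),
\[
R\Delta_tR-G\Delta_tG=AY_1+Y_2A^\top,\qquad Y_1=J(\Delta_tA)^\top R,\quad Y_2=G(\Delta_tA)J .
\]
Here $\|Y_1\|_F+\|Y_2\|_F\le8\tau_t/\aim^2$. By Lemma~\ref{lem:f}(a), the integral of this quantity against $|\omega|$ is at most $C_3\tau_t$, where $C_3$ does not depend on $\delta$. Using Lemma~\ref{lem:ref}(a), we obtain
\[
\Delta_{t+1}=2\int\cH(AY_1+Y_2A^\top)\,d\omega+E,\qquad\|E\|_F\le N^{-27}.
\]
It follows that $\|\Delta_{t+1}\|_F\le6C_3N\tau_t+N^{-27}$. Multiplying by $G_{t+1}(z')P$ and using Lemma~\ref{lem:ref}(c) gives $\tau_{t+1}\le80C_3\delta\tau_t+3N^{-27}$. For $\delta\le1/(160C_3)$ and large $N$, these bounds prove \eqref{eq:ind} at time $t+1$.

Finally, \eqref{eq:step} and $|f(x)-x|\le3$ give
\[
\|X_{t+1}-X^*\|_2\le(3+\|W_t\|_2+N^{-30})\lambda_t\le8\lambda_{t+1}.
\]
For $t=0$ the claimed bound is $\sigma_1^*\le8\lambda_0$, which holds.
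\end{proof}

\subsection{Diagrams}
A \emph{letter} is a deterministic matrix $Q\in\mathbb C^{N\times N}$ with $Q=PQP$ and $\|Q\|_2\le1$.

\begin{definition}[diagram]
A diagram of degree $k$ consists of vertices $0,1,\dots,a$ with $a\ge1$, letters $Q_1,\dots,Q_a$, and a forest $\cF$ with $k$ edges on these vertices. A component of $\cF$ is \emph{floating} if it has an edge and contains neither $0$ nor $a$. If there are $c$ floating components, the value of the diagram is the random matrix with entries
\[
F(i_0,i_a)=L^{c/2}\sum_{i_1,\dots,i_{a-1}\in[N]}\ \prod_{u=1}^aQ_u(i_{u-1},i_u)\prod_{\{u,v\}\in\cF}\xi_{i_ui_v}.
\]
The diagram is \emph{linked} if $0$ and $a$ lie in the same component of $\cF$, and \emph{split} otherwise.
\end{definition}

Let $\Lk_k$ and $\Sp_k$ be the closed absolutely convex hulls of the values of the linked and the split diagrams of degree $k$. The hulls are taken in the finite-dimensional space of complex matrix-valued functions of $\Omega$. Every letter belongs to $\Sp_0$.

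\begin{lemma}[closure rules]\label{lem:rules}
We have
\[
\cH(\Sp_k)\subseteq\Lk_{k+1},\qquad\Lk_j\Lk_k\subseteq\Lk_{j+k},\qquad\Lk_j\Sp_k\cup\Sp_k\Lk_j\subseteq\Sp_{j+k},\qquad\Sp_j\Lk_k\Sp_l\subseteq L^{-1/2}\,\Sp_{j+k+l}.
\]
\end{lemma}
\begin{proof}
By multilinearity it suffices to consider single diagrams. Applying $\cH$ adds the edge $\{0,a\}$, which creates no cycle in a split diagram. Multiplying two diagrams glues the last vertex of the first to the first vertex of the second. If one of them is linked, the glued component contains an outer endpoint, so no new floating component appears. In the last rule, the component that joins the ends of the middle diagram has an edge and contains neither outer endpoint. It is the only new floating component.
\end{proof}

The next lemma is the probabilistic core of the paper. It is proved in Appendix~\ref{app:mom}.

\begin{lemma}[moments of diagrams]\label{lem:mom}
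Assume $\nu/p\le\epsilon^2/L$ with $\epsilon\le1$. Let $1\le k\le L+1$ and $q=\lceil L/k\rceil$.
\begin{enumerate}
\item[(a)] If $F\in\Sp_k\cup\Lk_k$, then $\E\|F\|_2^{2q}\le N^4(336\epsilon)^{2qk}$.
\item[(b)] If $A\in\Sp_j$, $A'\in\Sp_{j'}$ and $j+j'+1=k$, then $\E\,\beta(A,A')^{2q}\le2N^4(336\epsilon)^{2qk}$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:ref}}
\emph{Step 1: expansion of $\Psi_t$.} For $z\in\operatorname{supp}\omega$ put $Q=Q_t(z)=S_t(z-S_t)^{-1}$, so that $(z-S_t)^{-1}=z^{-1}(I+Q)$. For real $s$ we have $|z-s|\ge|s|\,\aim/|z|\ge|s|\,\aim$. Hence $\aim\,Q$ is a letter. Near $W=0$ we have $\Psi_t(W)=\sum_{l\ge0}\Psi_{t,l}(W,\dots,W)$, where $\Psi_{t,0}=\Psi_t(0)$ and
\[
\Psi_{t,l}(F_1,\dots,F_l)=\int z^{-l-1}\bigl[(I+Q)F_1(I+Q)\cdots F_l(I+Q)-F_1\cdots F_l\bigr]\,d\omega .
\]
Let $l\ge1$, $F_i\in\Lk_{k_i}$ and $k=\sum_ik_i$. The bracket is a sum of fewer than $2^{l+1}$ products. Each contains some number $j\in[1,l+1]$ of factors $Q$, and no two of these are adjacent. By Lemma~\ref{lem:rules}, such a product lies in
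\[
\aim^{-j}L^{-(j-1)/2}\,\Sp_k\subseteq12^l\,\aim^{-1}\,\Sp_k .
\]
This is where the gain $L^{-1/2}$ is used. Since $|z|\ge\frac12$, Lemma~\ref{lem:f}(a) gives a constant $C_1\ge1$ with
\begin{equation}\label{eq:Psil}
\Psi_{t,l}(F_1,\dots,F_l)\in C_1^{l+1}\,\Sp_k .
\end{equation}

The constant term is $\Psi_{t,0}=\psi(S_t)$, where
\[
\psi(s)=\int\frac{s}{z(z-s)}\,d\omega=\int\frac{d\omega}{z-s}.
\]
The two expressions show that $|\psi(s)|\le C\min\{|s|,1/|s|\}$. After enlarging $C_1$, we get
\begin{equation}\label{eq:Psi0}
\Psi_{t,0}\in C_1\gamma_t\,\Sp_0,\qquad\gamma_t=\max_{i\le r}\min\{\sigma_i^*/\lambda_t,\ \lambda_t/\sigma_i^*\}.
\end{equation}
Note that $\gamma_t\le1$, $\gamma_t\le2\gamma_{t+1}$ and $\sum_t\gamma_t\le4r$. The last bound will make the failure probability independent of $\kappa$.

\emph{Step 2: the formal solution.} Set $W_{0,1}=-\cH(S_0)$ and $W_{0,k}=0$ for $k\ge2$. For $k\ge1$ define
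\begin{equation}\label{eq:rec}
W_{t+1,k}=2\cH\Bigl(\sum_{l\ge0}\ \sum_{k_1+\dots+k_l=k-1}\Psi_{t,l}(W_{t,k_1},\dots,W_{t,k_l})\Bigr),
\end{equation}
where all $k_i\ge1$. These matrices are real by Lemma~\ref{lem:f}(a). They are symmetric because the sum is invariant under reversing $(k_1,\dots,k_l)$. Define numbers $a_k$ by
\[
a_k=4\sum_{l\ge0}C_1^{l+1}\sum_{k_1+\dots+k_l=k-1}a_{k_1}\cdots a_{k_l}.
\]
Their generating function solves $a(1-C_1a)=4C_1\zeta$. The bound $4^k$ on Catalan numbers thus gives $a_k\le C_2^k$ with $C_2=16C_1^2$. We have $\|S_0\|_2=\gamma_0$. Induction on $t$, using \eqref{eq:Psil}, \eqref{eq:Psi0} and $\gamma_t\le2\gamma_{t+1}$, then shows that
\begin{equation}\label{eq:class}
W_{t,k}\in\gamma_ta_k\,\Lk_k\subseteq\gamma_tC_2^k\,\Lk_k .
\end{equation}

\emph{Step 3: the good event.} For a tuple $\bk=(k_1,\dots,k_l)$ with entries in $[L]$, put $|\bk|=\sum_ik_i$ and $\Pi_{t,\bk}=W_{t,k_1}\cdots W_{t,k_l}$. The empty tuple gives $I$. At most $2^{k-1}$ tuples have $|\bk|=k\ge1$. Consider the following inequalities, for all $t\ge0$:
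\begin{align}
\|W_{t,k}\|_2&\le\delta^k&&(1\le k\le L),\label{eq:E1}\\
\|P\Pi_{t,\bk}P\|_2&\le L^{-1/2}\delta^{|\bk|}&&(1\le|\bk|\le L),\label{eq:E2}\\
\beta(\Pi_{t,\bk}P,\,\Pi_{t+1,\bk'}P)&\le\delta^{1+|\bk|+|\bk'|}&&(|\bk|+|\bk'|\le L).\label{eq:E3}
\end{align}
For nonempty $\bk$, both $\Pi_{t,\bk}P$ and $\sqrt L\,P\Pi_{t,\bk}P$ lie in $\gamma_tC_2^{|\bk|}\Sp_{|\bk|}$, by \eqref{eq:class} and Lemma~\ref{lem:rules}. Take $C$ so large that Lemma~\ref{lem:mom} applies with $\epsilon=e^{-10}\delta/(336C_2)$. In that lemma $2qk\ge2L$. By Markov's inequality, each of the inequalities above fails with probability at most
\[
2(\gamma_t+\gamma_{t+1})N^4e^{-20L}\le2(\gamma_t+\gamma_{t+1})N^{-16}.
\]
The one exception is $\beta(P,P)\le\delta$. It does not depend on $t$, and fails with probability at most $2N^{-16}$. There are at most $3\cdot4^L\le N^2$ inequalities for each $t$, and $\sum_t\gamma_t\le4r$. So all of them hold with probability at least $1-N^{-12}$. We assume this from now on.

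\emph{Step 4: truncation.} Let $\rho=e^{30}$, and assume $y=4\rho\delta\le1/100$. Put
\[
\bar W_t(\zeta)=\sum_{k=1}^L\zeta^kW_{t,k},\qquad\bar W_t=\bar W_t(1).
\]
By \eqref{eq:E1}, $\|\bar W_t\|_2\le2\delta$ and $\|\Pi_{t,\bk}\|_2\le\delta^{|\bk|}$ for every $\bk$. For complex $|\zeta|\le\rho$, the resolvent $G=(z-\bar W_t(\zeta))^{-1}$ has norm at most $3$, and
\begin{equation}\label{eq:G}
G=\sum_{\bk}z^{-l-1}\zeta^{|\bk|}\,\Pi_{t,\bk},\qquad|z|^{-l-1}\le2^{|\bk|+1},
\end{equation}
where $l$ is the length of $\bk$. Let $\Theta=P(G-z^{-1}I)P$. Using \eqref{eq:E2} for $|\bk|\le L$, we obtain
\[
\|\Theta\|_2\le L^{-1/2}\sum_{k\ge1}y^k+\sum_{k>L}y^k\le\frac1{24\sqrt L}.
\]
Hence $\|zQ\Theta\|_2\le\frac12$. Since $I-S_tPGP=(I-S_t/z)(I-zQ\Theta)$, the matrix
\[
J=(I-S_tPGP)^{-1}S_t=(I-zQ\Theta)^{-1}zQ
\]
is well defined. It satisfies $J=PJP$ and $\|J\|_2\le2/\aim$. By the Woodbury identity, $z-S_t-\bar W_t(\zeta)$ is invertible, with inverse $G+GJG$. At $\zeta=1$ this is (b).

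It follows that $\Psi_t(\bar W_t(\zeta))=\int GJG\,d\omega$ is analytic in $|\zeta|\le\rho$ and has norm $O(1)$ there. By Cauchy's estimates, at $\zeta=1$ it differs from its Taylor polynomial of degree $L-1$ by $O(\rho^{-L})=O(N^{-30})$ in spectral norm. By \eqref{eq:rec}, the map $2\cH$ sends the value of that polynomial at $\zeta=1$ to $\bar W_{t+1}$. This proves (a).

For (c), expand both resolvents by \eqref{eq:G} with $\zeta=1$. Use \eqref{eq:E3} when $j=|\bk|+|\bk'|\le L$, and the bound $\beta(A,A')\le N\|A\|_2\|A'\|_2$ otherwise. At most $4^j$ pairs of tuples have total $j$, each with a coefficient of modulus at most $2^{j+2}$. Therefore
\[
\beta(G_t(z)P,G_{t+1}(z')P)\le4\delta\sum_{j\ge0}(8\delta)^j+4N\sum_{j>L}(8\delta)^j\le40\delta,
\]
where we used $N(8\delta)^L\le1$. \qed

\section{Discussion and future work}
We have shown that a method that stores only rank-$r$ factors needs no more entries than nuclear norm minimization, up to an absolute constant. In particular, the dependence on $\kappa$ questioned in \cite{ZN22} can be removed entirely without sample splitting. The constant in our proof is very large, and we make no claim about the empirical performance of Algorithm~\ref{alg:init}.

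Several questions remain. The independence of $\kappa$ comes from the initialization, which is a thresholding iteration. We do not know whether \GNMR{} attains the same bound from a random start, or from the usual one-step spectral estimate. That estimate can require a factor $\kappa^2$ more entries to be accurate \cite{CLY26}. Our proof also uses the analyticity of $f$, so it does not cover hard or soft thresholding. Finally, it would be useful to extend the diagram bounds to noisy observations.

\begin{thebibliography}{MGC11}
\bibitem[Che15]{Che15} Y.~Chen. Incoherence-optimal matrix completion. \emph{IEEE Trans. Inform. Theory}, 61(5):2909--2923, 2015.
\bibitem[CLY26]{CLY26} J.-F.~Cai, X.~Lu and J.~You. Near-optimal nonconvex matrix completion. arXiv:2609.17048, 2026.
\bibitem[CR09]{CR09} E.~J.~Cand\`es and B.~Recht. Exact matrix completion via convex optimization. \emph{Found. Comput. Math.}, 9(6):717--772, 2009.
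\bibitem[CT10]{CT10} E.~J.~Cand\`es and T.~Tao. The power of convex relaxation: near-optimal matrix completion. \emph{IEEE Trans. Inform. Theory}, 56(5):2053--2080, 2010.
\bibitem[DC20]{DC20} L.~Ding and Y.~Chen. Leave-one-out approach for matrix completion: primal and dual analysis. \emph{IEEE Trans. Inform. Theory}, 66(11):7274--7301, 2020.
\bibitem[Har26]{Har26} E.~Hariri. Optimal matrix completion. arXiv:2611.40571, 2026.
\bibitem[HW14]{HW14} M.~Hardt and M.~Wootters. Fast matrix completion without the condition number. In \emph{COLT}, 638--678, 2014.
\bibitem[JN15]{JN15} P.~Jain and P.~Netrapalli. Fast exact matrix completion with finite samples. In \emph{COLT}, 1007--1034, 2015.
\bibitem[KMO10]{KMO10} R.~H.~Keshavan, A.~Montanari and S.~Oh. Matrix completion from a few entries. \emph{IEEE Trans. Inform. Theory}, 56(6):2980--2998, 2010.
\bibitem[MGC11]{MGC11} S.~Ma, D.~Goldfarb and L.~Chen. Fixed point and Bregman iterative methods for matrix rank minimization. \emph{Math. Program.}, 128:321--353, 2011.
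\bibitem[MHT10]{MHT10} R.~Mazumder, T.~Hastie and R.~Tibshirani. Spectral regularization algorithms for learning large incomplete matrices. \emph{J. Mach. Learn. Res.}, 11:2287--2322, 2010.
\bibitem[MS12]{MS12} J.~A.~Mingo and R.~Speicher. Sharp bounds for sums associated to graphs of matrices. \emph{J. Funct. Anal.}, 262:2272--2288, 2012.
\bibitem[SL16]{SL16} R.~Sun and Z.-Q.~Luo. Guaranteed matrix completion via non-convex factorization. \emph{IEEE Trans. Inform. Theory}, 62(11):6535--6579, 2016.
\bibitem[TMC21]{TMC21} T.~Tong, C.~Ma and Y.~Chi. Accelerating ill-conditioned low-rank matrix estimation via scaled gradient descent. \emph{J. Mach. Learn. Res.}, 22(150):1--63, 2021.
\bibitem[Yan26]{Yan26} H.~Yan, Y.~Cao, Y.~Tong, Q.~Zhang, C.~Lu, X.~Hu and B.~Zhou. Achieving order-optimal matrix completion via nuclear norm minimization. arXiv:2612.05894, 2026.
\bibitem[ZL16]{ZL16} Q.~Zheng and J.~Lafferty. Convergence analysis for rectangular matrix completion using Burer-Monteiro factorization and gradient descent. arXiv:1605.07051, 2016.
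\bibitem[ZN22]{ZN22} P.~Zilber and B.~Nadler. GNMR: a provable one-line algorithm for low rank matrix recovery. \emph{SIAM J. Math. Data Sci.}, 4(2), 2022. arXiv:2106.12933.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:mom} (moments of diagrams)}\label{app:mom}
A \emph{network} is a finite vertex set $\mathcal V$ with two kinds of edges.
\begin{itemize}
\item The \emph{letter edges} are directed, and each carries a letter. They form one or two vertex-disjoint directed cycles, which cover all vertices except possibly one.
\item The \emph{sampling edges} form a multigraph $\cF$ with at most one cycle.
\end{itemize}
The value of the network is
\[
\mathrm{val}=\sum_{i:\mathcal V\to[N]}\ \prod_{u\to v}Q_{uv}(i_u,i_v)\prod_{\{u,v\}\in\cF}\xi_{i_ui_v}.
\]

\begin{lemma}\label{lem:net}
Assume $\nu/p\le\epsilon^2/L$ with $\epsilon\le1$. If $\cF$ has $K\le6L$ edges, and $c$ of its components contain an edge, then $|\E\,\mathrm{val}|\le N^4L^{-c/2}(336\epsilon)^K$.
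\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:mom}]
By Minkowski's inequality, we may assume that $F$, $A$ and $A'$ are single diagrams. The transpose and the conjugate of a diagram are diagrams of the same kind. In each case below we bound a $2q$-th power of a norm by a trace. The trace is the value of a network with $K=2qk\le6L$ sampling edges, multiplied by $\sqrt L$ for each floating component of each copy of a diagram. These components remain separate components of the network, so the factor $L^{-c/2}$ in Lemma~\ref{lem:net} cancels the multiplier. It remains to check the network conditions.

For (a), use $\|F\|_2^{2q}\le\Tr(FF^{\mathsf H})^q$. This glues $2q$ diagrams in a ring, so the letter edges form one cycle. Gluing the forests in a chain gives a forest, and closing the ring creates at most one cycle.

For (b), consider the operators $\mathcal K_1(Y)=\cH(YA^\top)A'$ and $\mathcal K_2(Y)=\cH(AY)A'$, with adjoints taken in the Frobenius inner product. Put $B=AA^{\mathsf H}$ and $B'=A'A'^{\mathsf H}$. Each is a concatenation of two split diagrams, so its endpoints lie in different trees. With the index $s$ taken modulo $q$, and all other indices summed over $[N]$,
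\begin{align*}
\Tr(\mathcal K_1^{\mathsf H}\mathcal K_1)^q&=\sum\ \prod_{s=1}^q\xi_{ij_s}\,B'(j_s,j_s')\,\xi_{ij_s'}\,\overline B(j_s',j_{s+1}),\\
\Tr(\mathcal K_2^{\mathsf H}\mathcal K_2)^q&=\sum\ \prod_{s=1}^q\xi_{i_sj_s}\,B'(j_s,j_{s+1})\,\xi_{i_sj_{s+1}}\,B(i_{s+1},i_s).
\end{align*}
In the first sum, the letter edges form one cycle that misses only $i$. The sampling edges form a forest, since $i$ is joined to $2q$ distinct trees. In the second sum, the letter edges form two cycles, one through the $i_s$ and one through the $j_s$. The only cycle of sampling edges is $j_1i_1j_2i_2\cdots j_qi_q$. Adding the two resulting bounds gives (b).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:net}]
Steps 1 and 2 adapt the argument of \cite{Har26}. Step 1 is the cycle inequality proved there, extended to letters and to two cycles. Hariri credits its matrix-unit construction to Albar, Junge and Zhao, and a related construction appears in \cite{MS12}. The gain $L^{-c/2}$ comes from Steps 3 and 4.

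\emph{Step 1: a deterministic bound.} Partition $\mathcal V$ into $w$ classes, and give each class $x$ a set $I_x\subseteq[N]$. Sum over the assignments $i$ that are constant on each class $x$, with value in $I_x$. We claim that
\begin{equation}\label{eq:cycle}
\Bigl|\sum_i\prod_{u\to v}Q_{uv}(i_u,i_v)\Bigr|\le N^3\nu^{|\mathcal V|-w}.
\end{equation}
Put $P^{[j]}=Pe_je_j^\top P$. These matrices are positive semidefinite, and
\[
\|P^{[j]}\|_2\le\nu,\qquad\sum_jP^{[j]}\preceq I,\qquad\sum_j(P^{[j]})^2\preceq\nu I .
\]
The product of entries along a letter cycle equals $\Tr\prod_{u\to v}(P^{[i_u]}Q_{uv})$, with the factors in cyclic order. If there are two cycles, let them act on the two factors of $\mathbb C^N\otimes\mathbb C^N$. In either case the summand is the trace of one ordered product, on a space of dimension at most $N^2$.

Suppose first that the cycles cover all vertices. For each class $x$, add a tensor factor with basis indexed by $\{0\}\cup I_x$ and matrix units $E_{ab}$. Replace the factor $P^{[i_u]}$ at a vertex $u\in x$ by
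\[
\sum_{j\in I_x}E_{0j}\otimes P^{[j]},\qquad\sum_{j\in I_x}E_{jj}\otimes P^{[j]},\qquad\sum_{j\in I_x}E_{j0}\otimes P^{[j]},\qquad\text{or}\qquad E_{00}\otimes\sum_{j\in I_x}P^{[j]},
\]
according as $u$ is the first, an intermediate, the last, or the only member of $x$ in the product. The matrix units force all members of a class to use the same index. Hence the all-zero diagonal block of the new product is the sum of the old products over all assignments. The four operators have norms at most $\sqrt\nu$, $\nu$, $\sqrt\nu$ and $1$. So a class $x$ contributes $\nu^{|x|-1}$, and taking the trace costs $N^2$.

If one vertex is uncovered, we first fix the index of its class, in at most $N$ ways. Each other member of that class then contributes a factor of norm at most $\nu$. This proves \eqref{eq:cycle}.

\emph{Step 2: cumulants.} Let $\chi_s$ be the $s$-th cumulant of $1-p^{-1}\mathbf 1_{(i,j)\in\Omega}$, so that $\chi_1=0$. On the circle $|z|=\frac13$ we have $|\log(1+p(e^z-1))|\le p$. Cauchy's estimates give, for $s\ge2$,
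\[
|\chi_s|\le s!\,3^sp^{1-s}\le(s-1)!\,6^sp^{1-s}.
\]
A sampling edge contributes zero unless exactly one of its endpoints has index at most $n_1$. We fix which endpoint this is for every edge, in one of $2^K$ ways. Each edge then specifies a position in $[n_1]\times[n_2]$.

By independence and the moment-cumulant formula, the expectation of $\prod\xi$ is a sum over partitions $\pi$ of the $K$ edges into blocks of size at least two. The term of $\pi$ is $\prod_{b\in\pi}\chi_{|b|}$ times the indicator that the edges of each block share one position. Different blocks are free to share a position too. Thus, for fixed $\pi$, the sum over indices has the form \eqref{eq:cycle}. Its classes are generated by identifying corresponding endpoints within each block.

\emph{Step 3: counting classes.} Let $\cF$ have $c_0$ components, including isolated vertices. As $\cF$ has at most one cycle, $|\mathcal V|\ge K-1+c_0$. The quotient graph has the $w$ classes as vertices and the $|\pi|$ blocks as edges. If it has $c_0'$ components, then $w\le|\pi|+c_0'$.

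Call a component of $\cF$ \emph{closed} if its edge set is a nonempty union of blocks, and let $c_1$ be the number of closed components. Each of the other $c-c_1$ components with an edge merges with at least one other component in the quotient. Hence $c_0-c_0'\ge(c-c_1)/2$, and
\[
|\mathcal V|-w\ge K-|\pi|-1+(c-c_1)/2 .
\]
Recall that $1/N\le\nu\le1/L$ and $\nu/p\le\epsilon^2/L$. By \eqref{eq:cycle}, the contribution of $\pi$ has modulus at most
\[
N^4\,6^K\,L^{-(c-c_1)/2}\,g(\pi),\qquad g(\pi)=\prod_{b\in\pi}(|b|-1)!\,(\epsilon^2/L)^{|b|-1}.
\]

\emph{Step 4: summing over partitions.} Let $\Sigma_k$ be the sum of $g(\pi)$ over the partitions without singletons of a set of size $k$, where $1\le k\le6L$. Such partitions have $k-|\pi|\ge k/2$. Moreover, $\prod_b(|b|-1)!$ counts the permutations whose cycles are the blocks of $\pi$, and none of these is the identity. The generating function of permutations by their number of cycles gives
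\[
\Sigma_k\le\epsilon^k\Bigl(\prod_{j<k}(1+j/L)-1\Bigr)\le\epsilon^k\,\frac{k^2}{2L}\,7^k\le\frac{(14\epsilon)^k}{L}.
\]
Fix the set of closed components, in at most $2^K$ ways. Then $\pi$ consists of a partition of each closed component and a partition of the remaining edges. The sum of $g(\pi)$ over these choices is at most $(14\epsilon)^KL^{-c_1}$. Since $c_1+(c-c_1)/2\ge c/2$, we conclude that
\[
|\E\,\mathrm{val}|\le N^4L^{-c/2}(2\cdot6\cdot2\cdot14\,\epsilon)^K.\qedhere
\]
\end{proof}

\section{Proof of Lemma~\ref{lem:f} (shrinkage function)}\label{app:f}
For large $N$ we have $2\le d\le2\sqrt L$. The function $f$ is analytic on $\mathbb C\setminus\{0\}$, and $f(z)-z\to0$ at infinity. Put $\phi=\pi/(6d)$, so that $\sin\phi\ge1/(3d)$. If $z$ makes an angle at most $\phi$ with the real axis, then $\operatorname{Re}z^{-2d}\ge|z|^{-2d}/2$. If also $|z|\le\frac12$, then
\begin{equation}\label{eq:tiny}
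|f(z)/z|\le4|z|^{-4}e^{-|z|^{-2d}/2}\le64e^{-4^d/2}\le N^{-31}.
\end{equation}
In particular, $|f(x)|\le N^{-30}$ for real $|x|\le\frac12$.

Let $\Gamma$ be the clockwise boundary of the two sectors $\{|z|\le1,\ \phi\le|\arg z|\le\pi-\phi\}$. Apply Cauchy's formula to $f(z)-z$ outside these sectors and a small disc around $0$, and let the disc shrink. For real $x\ne0$ we have $\int_\Gamma z(z-x)^{-1}dz=0$, so the result is
\[
f(x)-x=\frac1{2\pi i}\int_\Gamma\frac{f(z)}{z-x}\,dz .
\]
Let $\omega$ be the measure $f(z)\,dz/(2\pi i)$ restricted to $\Gamma\cap\{|z|\ge\frac12\}$. On its support, $\aim\ge1/(6d)\ge1/(12\sqrt L)$. On the omitted part of $\Gamma$ we have $|z-x|\ge|z|\sin\phi$. By \eqref{eq:tiny}, that part contributes $O(dN^{-31})$. This proves (b), where the case $x=0$ follows by continuity.

For (a), we show that $|f(z)|\le C\aim^2$ on the support, whose length is bounded. On the unit circle, $|1-z^{-2}|=2\aim$ and $|\exp(-z^{-2d})|\le e$. On the segment $z=se^{i\phi}$ with $\frac12\le s\le1$, we have $|1-z^{-2}|\le8(1-s+\phi)$ and $s^{-2d}\ge2d(1-s)$. Thus
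\[
|f(z)|\le64(1-s+\phi)^2e^{-d(1-s)}=O(d^{-2})=O(\aim^2).
\]
The other three segments follow by symmetry. The map $z\mapsto-z$ preserves the oriented contour and $f$ is odd, so $\int z^{-1}d\omega=0$. Conjugation reverses the contour and commutes with $f$, which gives the reality statement.

Finally, for $0<x\le1$ we have $0\le f(x)\le x^{-3}e^{-x^{-2d}}\le1$. For $x\ge1$ we have $0\le x-f(x)\le x(2x^{-2}+x^{-2d})\le3$. As $f$ is odd, $|f(x)-x|\le3$ for all real $x$. \qed

\section{Proof of Theorem~\ref{thm:local} (local convergence)}\label{app:local}
The argument is a standard local analysis of the Gauss-Newton method; compare \cite{CLY26}. The treatment of the minimal norm solution follows \cite[Section~4]{ZN22}.

Write $\sigma=\sigma_r^*$ and $s_t=\min\{\sigma_r(U_t),\sigma_r(V_t)\}$. We show by induction that $h_t\le2^{-t}\sqrt p\,\sigma/100$ and $s_t^2\ge\sigma/2$. Both hold at $t=0$, where $s_0^2=\sigma_r(U_0V_0^\top)\ge0.99\sigma$. Fix $t$, and write
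\[
U=U_t,\qquad V=V_t,\qquad X=UV^\top,\qquad e=\|X-X^*\|_F,\qquad D=U^\top U-V^\top V .
\]
Let $P_U,P_V$ project onto the column spaces of $U,V$, and let $P_*$ project onto that of $X^*$. Let $\cT_t$ be the tangent space at $X$.

\emph{The fitted matrix.} Since $P_U$ and $P_*$ have equal rank,
\[
\|(I-P_*)P_U\|_2=\|(I-P_U)P_*\|_2=\|(I-P_U)(X^*-X)X^{*\dagger}\|_2\le e/\sigma,
\]
and likewise for the row spaces. Every $Z\in\cT_t$ equals $P_UZ+(I-P_U)ZP_V$. Its component orthogonal to $\cT$ therefore has norm at most $2(e/\sigma)\|Z\|_F\le\sqrt p\,\|Z\|_F/50$. With \eqref{eq:tangent}, this gives
\begin{equation}\label{eq:Tt}
\|\PO(Z)\|_F\ge\tfrac12\sqrt p\,\|Z\|_F\qquad\text{for all }Z\in\cT_t .
\end{equation}
Let $\Delta=(\Delta_U,\Delta_V)=(U_{t+1}-U,\,V_{t+1}-V)$. By \eqref{eq:gnmr}, the matrix $\hat X=X+U\Delta_V^\top+\Delta_UV^\top$ minimizes $\|\PO(\hat X-X^*)\|_F$ over $\cT_t$. The component of $X^*$ orthogonal to $\cT_t$ is
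\[
E=(I-P_U)(X^*-X)X^{*\dagger}(X^*-X)(I-P_V),\qquad\|E\|_F\le e^2/\sigma .
\]
The matrix $\PO(\hat X-X^*+E)$ is the orthogonal projection of $\PO(E)$ onto $\PO(\cT_t)$. By \eqref{eq:Tt},
\begin{equation}\label{eq:fit}
\|\hat X-X^*\|_F\le(1+2/\sqrt p)\|E\|_F\le\frac{3e^2}{\sqrt p\,\sigma}.
\end{equation}
In particular, $\|\hat X-X\|_F\le1.03e$.

\emph{The step.} By \eqref{eq:Tt}, the kernel of the least squares problem is $\mathcal N=\{(UB,-VB^\top):B\in\mathbb R^{r\times r}\}$. Put $Z=\hat X-X$. One solution of $U\Delta_V^\top+\Delta_UV^\top=Z$ is given by $\Delta_V^\top=U^\dagger Z$ and $\Delta_U=(I-P_U)Z(V^\top)^\dagger$, and it has norm at most $\|Z\|_F/s_t$. So the component of $\Delta$ orthogonal to $\mathcal N$ has norm at most $1.03e/s_t$.

The minimal norm solution $(\tilde U,\tilde V)=\Delta+\frac{1+\alpha}2(U,V)$ is orthogonal to $\mathcal N$. Since $\langle(U,V),(UB,-VB^\top)\rangle=\langle D,B\rangle$, the component of $\Delta$ in $\mathcal N$ has norm at most $(1+\alpha)\|D\|_F/s_t$. Altogether,
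\begin{equation}\label{eq:stepsize}
\|\Delta\|_F\le1.03h_t/s_t\le1.5h_t/\sqrt\sigma .
\end{equation}
Orthogonality to $\mathcal N$ also means that $\tilde U^\top U=V^\top\tilde V$. It follows that
\[
U_{t+1}^\top U_{t+1}-V_{t+1}^\top V_{t+1}=-\alpha D+\Delta_U^\top\Delta_U-\Delta_V^\top\Delta_V .
\]
We have $U_{t+1}V_{t+1}^\top=\hat X+\Delta_U\Delta_V^\top$ and $\alpha(1+\alpha)=0$. Hence \eqref{eq:fit} and \eqref{eq:stepsize} give
\[
h_{t+1}\le\frac{3e^2}{\sqrt p\,\sigma}+\frac32\|\Delta\|_F^2\le\frac{7h_t^2}{\sqrt p\,\sigma}\le\frac{h_t}2 .
\]
By \eqref{eq:stepsize}, the steps taken so far have total length at most $0.03\sqrt\sigma$. Thus $s_{t+1}\ge s_0-0.03\sqrt\sigma\ge\sqrt{\sigma/2}$, which completes the induction.

If the factors are rebalanced before each step, then $D=0$ and $s_t^2=\sigma_r(X)\ge0.99\sigma$ at every step. The same estimates then hold for every $\alpha$, with $h_t=e$. \qed

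\end{document}
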